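\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\newtheorem{setup}[thm]{Set-Up}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Oh}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ord}{\operatorname{ord}}

\title{Surfaces with $p_g=5$, $q=4$ and the uniqueness of Schoen's family}
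\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2007 C.~Schoen constructed a four-dimensional family of minimal surfaces with $p_g=5$, $q=4$ and $K^2=16$ which are not fibred over any curve of genus $\ge2$. These surfaces attain equality in the Castelnuovo--de Franchis inequality $p_g\ge 2q-3$. It has remained open whether there are other such surfaces with $q=4$, and even whether $K^2=17$ is possible.

We prove that there are no others. The minimal surfaces of general type with $p_g=5$, $q=4$ and no pencil of genus $\ge2$ form a single irreducible family. Each of them is embedded in its Albanese variety and is determined there, up to translation, by its homology class.
\end{abstract}

\section*{Introduction}

Let $S$ be a minimal complex surface of general type with no pencil of genus $\ge 2$, that is, with no fibration onto a curve of genus $\ge2$. By the theorem of Castelnuovo and de Franchis, the kernel of
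\[\textstyle\bigwedge^2H^0(\Omega^1_S)\to H^0(K_S)\]
contains no nonzero decomposable vector, and so $p_g\ge 2q-3$. It is an old problem to describe the surfaces for which equality holds. We solve it for $q=4$.

Let $C$ be a curve of genus $2$, embedded in its Jacobian $B$, and let $\Delta\subset B\times B$ be the diagonal. Schoen \cite{Sc} proved that the reducible surface
\[Z_C=(C\times C)\cup\Delta\subset B\times B\]
can be smoothed if the ambient abelian variety is deformed with it. The smooth surfaces in the resulting irreducible family are called \emph{Schoen surfaces}.

\begin{thm}\label{main}
Let $S$ be a minimal surface of general type with $p_g=5$, $q=4$ and no pencil of genus $\ge2$. Then:
\begin{enumerate}
\item $K_S^2=16$ and the Albanese map of $S$ is a closed embedding.
\item $S$ is a Schoen surface. The surfaces satisfying the hypothesis form one connected component of the moduli space, which is irreducible of dimension $4$.
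\item If $S'$ is another such surface and an isomorphism $\Alb(S')\simeq\Alb(S)$ takes the homology class of $S'$ to that of $S$, then it takes $S'$ to a translate of $S$.
\end{enumerate}
\end{thm}

For $q=3$ equality holds only for the symmetric square of a curve of genus $3$, by Hacon--Pardini \cite{HP} and Pirola \cite{Pi}. Mendes Lopes and Pardini studied the general problem in \cite{MP}, and together with Pirola they proved that $q=5$ does not occur \cite{MPP}. We do not consider $q\ge6$.

For $q=4$, Barja, Naranjo and Pirola \cite{BNP} proved that $K_S^2\ge16$, and the bound $h^{1,1}\ge 11$ of Causin and Pirola \cite{CP} gives $K^2_S\le17$. Schoen surfaces have $K^2=16$. Their canonical map was described by Ciliberto, Mendes Lopes and Roulleau \cite{CMR}, and explicit models were given by Rito, Roulleau and Sarti \cite{RRS}. Those two papers concern the family already constructed. Our task is to show that an arbitrary surface with the given invariants belongs to it.

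The proof recovers the degeneration $Z_C$ from the cohomology of $S$. We first put the cup product on $H^1(S,\C)$ in a normal form. The index theorem then excludes $K_S^2=17$ and determines the class of $S$ in $\Alb(S)$ over the real numbers (Section~2).

To determine this class over the integers, we use the Fourier--Mukai transform of $\Oh_S$, in the spirit of \cite{PP} and \cite{LP}. It is a sheaf of rank $2$ with a single singular point, and its Chern classes force the self-intersection of $S$ in $\Alb(S)$ to be $8$ (Section~3). It follows that $S$ is embedded and semiregular (Section~4), and that $H^1(S,\Z)$, with its cup product, is one specific module over the Eisenstein integers (Section~5).

Finally we apply Bloch's theorem, which Schoen used to smooth $Z_C$, to move $S$ over the whole period domain. Over the point $B\times B$ the only possible limit is a translate of $Z_C$ (Section~6).

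\subsection*{Notation and general set-up}

We work over $\C$. The following assumptions hold throughout.

\begin{setup}\label{setup}
$S$ is a minimal surface of general type with $p_g=5$, $q=4$ and no pencil of genus $\ge 2$. In particular $\chi(\Oh_S)=2$ and, by Noether's formula, $K_S^2=28-h^{1,1}(S)$.
\end{setup}

We write $\alpha\colon S\to A$ for the Albanese map and put
\[\hat A=\Pic^0(S),\qquad V=H^0(\Omega^1_S),\qquad H=H^1(S,\Z),\qquad \Lambda=H^\vee.\]
Both $H_k(A,\Z)$ and $H^k(\hat A,\Z)$ are identified with $\bigwedge^k\Lambda$, the group of alternating $k$-forms on $H$. Products of such forms are exterior products. The classes $\Phi=\alpha_*[S]$ and $\ell=\frac12\alpha_*K_S$ are the forms
\[\Phi(a,b,c,d)=\int_Sa\wedge b\wedge c\wedge d,\qquad
\ell(a,b)=\frac12\int_Sc_1(K_S)\wedge a\wedge b .\]

\section{Preliminaries}

Besides the standard theory of surfaces, we use the following results.

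\begin{enumerate}
\item[(A)] A minimal surface of general type with $p_g=5$ and $q=4$ has $K^2\ge16$ \cite{BNP}.

\item[(B)] If a minimal surface is fibred over a curve of genus $b\ge2$ with fibres of genus $g\ge2$, then $K^2\ge8(b-1)(g-1)$. Equality implies that the fibration is isotrivial \cite{Be}.

\item[(C)] The canonical image of a surface of general type with $q\ge3$ is a surface \cite{Xi}.

\item[(D)] The set of $\tau\in\hat A$ with $H^1(S,\tau)\ne0$ is a finite union of torsion translates of abelian subvarieties \cite{GL,Si}. Let $\sP$ be the normalized Poincar\'e bundle on $S\times\hat A$ and $p$ the projection to $\hat A$. In an analytic neighbourhood of the origin, with linear coordinate $t\in H^1(\Oh_S)$, the sheaves $R^ip_*\sP$ are the cohomology sheaves of the complex
\[H^0(\Oh_S)\otimes\Oh\xrightarrow{\ \wedge t\ }H^1(\Oh_S)\otimes\Oh
\xrightarrow{\ \wedge t\ }H^2(\Oh_S)\otimes\Oh\]
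(see \cite{GL}).

\item[(E)] A smooth surface $Z$ in a smooth projective fourfold $X$, with normal bundle $N$, is \emph{semiregular} if the natural map $H^1(\Omega^3_X)\to H^1(N^\vee\otimes K_Z)$ is surjective. In this case $Z$ extends to every sufficiently small projective deformation of $X$, over a smooth base, along which its class stays of type $(2,2)$ \cite{Bl}.
\end{enumerate}

\begin{lem}\label{sigma}
The map $\bigwedge^2V\to H^0(K_S)$ is surjective, and its kernel is spanned by a bivector $\sigma$ of rank $4$.
\end{lem}

\begin{proof}
The kernel is nonzero because $p_g=5$. Its projectivization misses the Pl\"ucker quadric, and so it is a single point.
\end{proof}

\begin{lem}\label{genera}
Let $D\ne0$ be a connected effective divisor on $S$ with $D^2\ge0$. Then the geometric genera of its components add up to at least $3$.
\end{lem}

\begin{proof}
Otherwise $\alpha(D)$ lies in a translate of an abelian subvariety $A'$ of dimension $\le2$. The image of $S$ in $A/A'$ generates $A/A'$, so it is either a curve of genus $\ge2$ or a surface. The first case is excluded by assumption. In the second, $D$ is contracted by a generically finite morphism, and so $D^2<0$.
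\end{proof}

\section{Estimation of the cup product}

\begin{prop}\label{normalform}
We have $K_S^2=16$ and $c_2(S)=8$, and the cup product $\bigwedge^2H^1(S,\C)\to H^2(S,\C)$ is surjective. Moreover $V$ has a basis $z_1,\dots,z_4$ such that
\begin{equation}\label{Phi}
\Phi=\frac{\mu^2}{2}+\xi+\bar\xi,\qquad
\mu=-i\sum_{j=1}^4\zeta_j\bar\zeta_j,\qquad
\xi=\zeta_1\zeta_2\bar\zeta_3\bar\zeta_4,
\end{equation}
where $\zeta_j,\bar\zeta_j$ is the basis of $\Lambda_\C$ dual to $z_j,\bar z_j$.
\end{prop}

\begin{proof}
The space $\bigwedge^2V$ carries the symmetric Pl\"ucker form and the Hermitian form $Q(x,y)=\int_Sx\wedge\bar y$. The latter is positive semidefinite with kernel $\C\sigma$, and $\sigma$ is not isotropic for the former. By Takagi's factorization, applied on the Pl\"ucker orthogonal of $\sigma$, there is a basis of $\bigwedge^2V$ which is orthonormal for the Pl\"ucker form and orthogonal for $Q$.

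The group $SL(V)$ maps onto the special orthogonal group of the Pl\"ucker form. We can therefore choose a basis $z_j$ of $V$ such that these six vectors are, in any prescribed order, proportional to
\[u_1^\pm=z_{12}\pm z_{34},\qquad u_2^\pm=z_{13}\pm z_{42},\qquad
u_3^\pm=z_{14}\pm z_{23},\]
where $z_{jk}=z_j\wedge z_k$. Write $Q(u_k^\pm,u_k^\pm)=2(a_k\pm b_k)$. Thus
\[Q(z_{12},z_{12})=Q(z_{34},z_{34})=a_1,\qquad Q(z_{12},z_{34})=b_1,\]
and similarly for $k=2,3$. Let $\lambda_1\ge\dots\ge\lambda_5>\lambda_6=0$ be the six numbers $a_k\pm b_k$. We choose the order so that $\lambda_1=a_1+b_1$ and $\lambda_6=a_1-b_1$, and we put $T=a_1+a_2+a_3=\frac12\sum\lambda_j$.

Now consider the Hermitian form $\langle x,y\rangle=\int_Sx\wedge\bar y$ on $V\otimes\bar V$. We have
\[\langle z_j\bar z_k,z_r\bar z_s\rangle=Q(z_{js},z_{kr}),\]
so its matrix consists of four blocks of size $4$. On the vectors $z_j\bar z_j$, and on $z_1\bar z_2,z_2\bar z_1,z_3\bar z_4,z_4\bar z_3$, the blocks are respectively
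\[\begin{pmatrix}0&a_1&a_2&a_3\\a_1&0&a_3&a_2\\a_2&a_3&0&a_1\\a_3&a_2&a_1&0\end{pmatrix},
\qquad
\begin{pmatrix}-a_1&0&b_3&-b_2\\0&-a_1&-b_2&b_3\\b_3&-b_2&-a_1&0\\-b_2&b_3&0&-a_1\end{pmatrix}.\]
The other two arise from the second by permuting the indices cyclically. The first block has eigenvalues $T$ and $2a_k-T$, and the second has eigenvalues $-a_1\pm b_2\pm b_3$. The sixteen eigenvalues are therefore
\[T\qquad\text{and}\qquad\lambda_j+\lambda_k-T\quad(j<k).\]

By the Hodge index theorem only one eigenvalue is positive. Hence $\lambda_j+\lambda_k\le T$, and a zero eigenvalue can come only from a pair with maximal sum. Suppose that there is a zero eigenvalue.
\begin{itemize}
\item If $\lambda_1=\dots=\lambda_r>\lambda_{r+1}$ with $r\ge2$, then $\sum\lambda_j=4\lambda_1$. Since $\lambda_5>0$, we get $r\le3$, and there are at most three zero eigenvalues.
\item If $\lambda_1>\lambda_2$, the relevant pairs are $(1,k)$ with $\lambda_k=\lambda_2$. There are at most four, and there are four only if $\lambda_2=\dots=\lambda_5=\lambda_1/2$.
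\end{itemize}

The form thus has rank $\ge12$. So $h^{1,1}\ge12$, that is, $K_S^2\le16$. By (A) equality holds. In particular $c_2(S)=8$ and $V\otimes\bar V$ maps onto $H^{1,1}(S)$. With Lemma~\ref{sigma}, this proves that the cup product is surjective.

After rescaling the $z_j$ by a common factor, the $\lambda_j$ are $2,1,1,1,1,0$. This means that $a_1=a_2=a_3=b_1=1$ and $b_2=b_3=0$, which is \eqref{Phi}.
\end{proof}

A curve contracted by $\alpha$ would be orthogonal to the image of the cup product. Hence \emph{$\alpha$ is finite}, $S$ contains no rational curve, and $K_S$ is ample. We also record the identities
\begin{equation}\label{v}
\mu\xi=\xi^2=0,\qquad \xi\bar\xi=\frac{\mu^4}{24}.
\end{equation}

\section{Chern classes of the Fourier--Mukai transform}

\begin{lem}\label{V1}
$H^1(S,\tau)=0$ for every nontrivial $\tau\in\hat A$.
\end{lem}

\begin{proof}
Suppose not. By (D) we may take $\tau$ of finite order $n>1$, with $u=h^1(\tau)>0$. Then $h^0(\Omega_S^1\otimes\tau^{-1})=u$ and $h^0(K_S\otimes\tau^{-1})=u+2$. The Segre variety $\mathbb P^3\times\mathbb P^{u-1}$ has dimension $u+2$. Hence there are nonzero $\omega\in V$ and $\eta\in H^0(\Omega^1_S\otimes\tau^{-1})$ with $\omega\wedge\eta=0$.

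Let $S'\to S$ be the cyclic \'etale cover defined by $\tau$, and let $\Gamma$ be its group. On $S'$ the forms $\omega$ and $\eta$ are linearly independent. They therefore come from a fibration $f'\colon S'\to B'$, where $B'$ has genus $b\ge2$. This fibration is preserved by $\Gamma$, which acts faithfully on $\C\eta$ and hence on $B'$.

We obtain a fibration $f\colon S\to E=B'/\Gamma$ with the same general fibre $F$, of genus $g$ say. The form $\omega$ descends to $E$, so $E$ is elliptic. An abelian cover cannot have exactly one branch point. Thus $B'\to E$ has at least two, and $2b-2\ge n$.

Since $S'\to S$ is \'etale, the fibre of $f$ over a branch point is multiple. Write it as $mF_0$, with $m\ge2$ and $F_0$ primitive. Lemma~\ref{genera} gives
\[3\le h^1(\Oh_{F_0})=1+\frac{g-1}{m},\]
so $g\ge5$. By (B),
\[16n=K_{S'}^2\ge8(b-1)(g-1)\ge16n.\]
Hence $f'$ and $f$ are isotrivial. The surface $S$ is then birational to a diagonal quotient $(F\times B'')/G$ with $B''/G=E$, and $4=q(S)=g(F/G)+1$. So $S$ maps onto a curve of genus $3$, a contradiction.
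\end{proof}

Put $\sG=R^2p_*\sP$. By Lemma~\ref{V1}, away from the origin $\sG$ is locally free of rank $2$ and the other direct images vanish. Near the origin, the complex in (D) has the form $\Oh\to\Oh^4\to\Oh^5$. By Lemma~\ref{sigma}, its fibre at every $t\ne0$ is exact at the first two terms. By the acyclicity lemma it is a free resolution of $\sG$.

Thus $Rp_*\sP=\sG[-2]$. The Grothendieck--Riemann--Roch formula $\ch(\sG)=p_*(e^{c_1(\sP)}\operatorname{td}(S))$ reads
\begin{equation}\label{chG}
\ch(\sG)=2+\ell+\Phi .
\end{equation}
In particular $\ell=c_1(\sG)$ is integral.

\begin{lem}\label{c4}
$c_3(\sG)=0$ and $c_4(\sG)=-5$.
\end{lem}

\begin{proof}
Let $\pi$ be the blow-up of $\hat A$ at the origin, with exceptional divisor $D$. Dividing the differentials by an equation of $D$, we obtain near $D$ a complex
\[\Oh(2D)\to\Oh(D)^4\to\Oh^5 .\]
It is fibrewise exact at the first two terms, and it contains the pull-back of the resolution of $\sG$ as a subcomplex. Its cokernel is $\tilde\sG=\pi^*\sG/\text{torsion}$, which is therefore a vector bundle of rank $2$.

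Comparing the two complexes gives, in the Grothendieck group,
\[[\tilde\sG]=[L\pi^*\sG]+([\Oh(2D)]-1)-4([\Oh(D)]-1).\]
Hence
\[c(\tilde\sG)=\pi^*c(\sG)\,\frac{1+2D}{(1+D)^4}
=\pi^*c(\sG)\,(1-2D+2D^2-5D^4).\]
Now $D\cdot\pi^*c_j(\sG)=0$ for $j>0$, and $D^4=-1$. The lemma follows from $c_3(\tilde\sG)=c_4(\tilde\sG)=0$.
\end{proof}

\begin{prop}\label{numbers}
We have $\ell=\sqrt3\,\mu$ and $\int_{\hat A}\xi\bar\xi=1$. In particular $\ell$ has Pfaffian $9$, and $\alpha_*[S]$ has self-intersection $8$ in $A$.
\end{prop}

\begin{proof}
Write $c_j=c_j(\sG)$. By \eqref{chG} we have $c_1=\ell$, $c_2=\ell^2/2-\Phi$ and $\ch_3(\sG)=\ch_4(\sG)=0$. By Lemma~\ref{c4}, the last two equalities become
\begin{equation}\label{newton}
\ell\Phi=\frac{\ell^3}{6},\qquad \int_{\hat A}(c_1^4-4c_1^2c_2+2c_2^2)=-20.
\end{equation}

The form $\ell$ has type $(1,1)$, and $i\ell(z,\bar z)>0$ for $0\ne z\in V$ because $K_S$ is ample. Choose a basis $y_j$ of $V$, with dual basis $\eta_j$, such that
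\[\mu=\sum e_j,\qquad \ell=\sum t_je_j,\qquad
e_j=-i\eta_j\bar\eta_j,\qquad 0<t_1\le\dots\le t_4.\]
The coefficient of $e_je_k$ in $\Phi$ is $q_{jk}=Q(y_j\wedge y_k,y_j\wedge y_k)$, which is positive by Lemma~\ref{sigma}.

Multiply the first equation in \eqref{newton} by $e_j$. The result says that the sum of $q_{rs}/(t_rt_s)$ over the three pairs not containing $j$ equals $1$. The sum over all six pairs is then $2$, and so
\[\sum_{k\ne j}\frac{q_{jk}}{t_jt_k}=1\qquad(j=1,\dots,4).\]
By \eqref{Phi} and \eqref{v}, the first equation in \eqref{newton} also holds with $\sqrt3\,\mu$ in place of $\ell$. The same computation therefore gives $\sum_{k\ne j}q_{jk}=3$.

For $j=1$ we get $t_1t_4\ge3$, with equality only if $t_2=t_3=t_4$. For $j=4$ we get $t_1t_4\le3$, with equality only if $t_1=t_2=t_3$. Hence every $t_j$ equals $\sqrt3$.

Now $c_2=\mu^2-\xi-\bar\xi$, and \eqref{v} gives
\[c_1^4-4c_1^2c_2+2c_2^2=(216-288+52)\,\xi\bar\xi=-20\,\xi\bar\xi.\]
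So $\int_{\hat A}\xi\bar\xi=1$. Finally $\ell^4/24=9\,\xi\bar\xi$ and $\Phi^2=8\,\xi\bar\xi$.
\end{proof}

\begin{cor}\label{even}
$K_S\cdot D$ is even for every divisor $D$ on $S$.
\end{cor}

\begin{proof}
Up to sign, the bivector inverse to $\ell$ is $\theta=\frac{i}{\sqrt3}\sum z_j\wedge\bar z_j$. Since $\ell$ is integral with Pfaffian $9$, we have $9\theta\in\bigwedge^2H$. From \eqref{Phi} we get $\int_S\theta\wedge a\wedge b=\ell(a,b)$ for all $a,b$. As the cup product is surjective, $K_S=2\theta$ in $H^2(S,\Q)$. Hence $9K_S\cdot D$ is even.
\end{proof}

\section{The Albanese map}

The use of $\sigma$ to compare Chern classes in the next proof follows \cite{BNP}.

\begin{prop}\label{unram}
$\Omega^1_S$ is generated by global sections.
\end{prop}

\begin{proof}
Let $\sE$ be the image of $V\otimes\Oh_S\to\Omega^1_S$, and let $F$ be the fixed part of $|K_S|$. By Lemma~\ref{sigma}, $F$ is the divisor of the determinant of $\sE^{\vee\vee}\to\Omega_S^1$.

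The subsheaf $\sE^\vee\subset V^\vee\otimes\Oh_S$ is saturated, and its general fibre is Lagrangian for $\sigma$. Thus $\sigma$ identifies it with the kernel of $V\otimes\Oh_S\to\sE$. It follows that $\ch_2(\sE^\vee)+\ch_2(\sE)=0$, that is,
\begin{equation}\label{length}
2\ch_2(\sE^{\vee\vee})=\operatorname{length}(\sE^{\vee\vee}/\sE)\ge0.
\end{equation}
We have $2\ch_2(\Omega^1_S)=K_S^2-2c_2(S)=0$. By \eqref{length}, it is therefore enough to prove that $F=0$.

Put $M=K_S-F$. We claim that $M^2\ge10$. By (C) and Lemma~\ref{sigma}, the canonical image $\Sigma$ is a nondegenerate surface in a smooth quadric of $\mathbb P^4$, namely the hyperplane section of the Pl\"ucker quadric defined by $\sigma$. So $\Sigma$ is cut on this quadric by a hypersurface of degree $k\ge2$. If $d$ is the degree of the canonical map, then $M^2\ge2kd$. There are two cases to exclude.

If $d=1$ and $k\le4$, the $m$-canonical forms of $S$ give sections of $\Oh(m(k-3))$ on the normalization of $\Sigma$. This forces $K_S^2\le8$, which is false.

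If $d=k=2$, the covering involution acts on $H^0(K_S)$ by a scalar. It also acts by a scalar on $V$, since otherwise both of its eigenspaces in $\bigwedge^2V$ would contain nonzero decomposable vectors. Hence it acts trivially on $H^0(K_S)$. This is impossible, because a resolution of an intersection of two quadrics in $\mathbb P^4$ has $p_g=0$. The claim is proved.

The index theorem now gives $K_S\cdot M\ge13$. Suppose that $F\ne0$. By Corollary~\ref{even} and the ampleness of $K_S$, the divisor $F$ is an integral curve with $K_S\cdot F=2$. The index theorem gives $F^2\le0$. If $F^2=0$, then $p_a(F)=2$, contrary to Lemma~\ref{genera}. Since $F$ is not rational, it is a smooth elliptic curve with $F^2=-2$.

The quotient $\mathcal L=\Omega^1_S/\sE^{\vee\vee}$ is then a line bundle on $F$. It is a quotient of $\Omega^1_S|_F$, which is an extension of $\Oh_F$ by a line bundle of degree $2$. So $\deg\mathcal L\ge0$, and
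\[\ch_2(\sE^{\vee\vee})=-\deg\mathcal L+\frac{F^2}{2}<0.\]
This contradicts \eqref{length}.
\end{proof}

Thus $\alpha$ is unramified, and $\sigma$ identifies its normal bundle $N$ with $\Omega^1_S$.

\begin{prop}\label{embedding}
The map $\alpha$ is a closed embedding, and $S\subset A$ is semiregular.
\end{prop}

\begin{proof}
By Proposition~\ref{numbers}, the difference map $\delta\colon S\times S\to A$ has degree $8$. The finite part of its Stein factorization is an open map. Hence every connected component of $\delta^{-1}(0)$ contributes a positive integer to this degree.

Since $\alpha$ is unramified, the diagonal is an open and closed subscheme of $\delta^{-1}(0)$. By the excess intersection formula \cite[Ch.~9]{Fu}, it contributes $c_2(N)=8$. So there is no other component, and $\alpha$ is injective.

Under the isomorphisms $N^\vee\otimes K_S\simeq T_S\otimes K_S\simeq\Omega^1_S$, the composition
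\[\Omega^1_A\xrightarrow{\ \wedge\sigma\ }\Omega^3_A\longrightarrow N^\vee\otimes K_S\]
is, up to sign, the restriction of $1$-forms. It is surjective on $H^1$ by Proposition~\ref{normalform}. Therefore $S$ is semiregular.
\end{proof}

\section{The integral structure}

In this section we show that the triple $(H,\ell,\Phi)$ does not depend on $S$. Let $\eps=e^{2\pi i/3}$ and put
\[W=\langle\zeta_1,\zeta_2,\bar\zeta_3,\bar\zeta_4\rangle\subset\Lambda_\C,\qquad\rho=3\xi .\]
By Propositions~\ref{normalform} and~\ref{numbers}, we have $\ell\in W\wedge\bar W$ and
\begin{equation}\label{rho}
\rho+\bar\rho=3\Phi-\frac{\ell^2}{2}\in{\textstyle\bigwedge^4}\Lambda,\qquad
\int_{\hat A}\rho\bar\rho=\int_{\hat A}\frac{\ell^4}{24}=9 .
\end{equation}

\begin{lem}\label{eisenstein}
The group $H$ is a free $\Z[\eps]$-module of rank $4$ in such a way that:
\begin{enumerate}
\item $W$ is the space of $\Z[\eps]$-linear maps $H\to\C$;
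\item $\rho$ is the determinant with respect to some basis;
\item $\ell=h+\bar h$, where $h$ is a unimodular skew-Hermitian form with values in $\Z[\eps]$, and $ih$ has signature $(2,2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors $x\in\Lambda_\C$ for which $x\wedge(\rho+\bar\rho)$ is decomposable are exactly those of $W\cup\bar W$. Hence every automorphism of $\C$ preserves the pairs $\{W,\bar W\}$ and $\{\rho,\bar\rho\}$. So $W$ and $\rho$ are defined over an imaginary quadratic field $\K$.

Let $R$ be the localization of the ring of integers of $\K$ at a prime, with uniformizer $\varpi$ and valuation $\ord$. Put $M=W\cap\Lambda_R$ and $M'=\bar W\cap\Lambda_R$. Apply the theorem on elementary divisors to the injection $M'\to\Lambda_R/M$. We find vectors $y_1,\dots,y_4$ giving a basis of $\Lambda_R/M$, and a basis of $M'$ of the form
\[x_j'=x_j+\varpi^{n_j}y_j,\qquad x_j\in M,\quad n_j\ge0.\]
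If all the $n_j$ are positive, the $x_j$ are a basis of $M$. This happens when the prime is ramified, because conjugation then exchanges $M$ and $M'$ and is trivial modulo $\varpi$.

Let $r$ and $r'$ be the orders of $\rho$ and $\bar\rho$ with respect to $\bigwedge^4\Lambda_R$. By \eqref{rho},
\begin{equation}\label{orders}
r+r'+\sum n_j=\ord(9).
\end{equation}
Suppose that one of $r,r'$ is negative. Since $\rho+\bar\rho$ is integral, we have $r=r'=-k$ with $k>0$, and $\varpi^k\rho\equiv-\varpi^k\bar\rho$ modulo $\varpi^k$. Multiplying this congruence by $x_j'$ gives $n_j\ge k$ for all $j$. Then $\ord(9)\ge2k>0$.

At a prime not dividing $3$ we therefore have $r=r'=0$ and all $n_j=0$, so $\Lambda_R=M\oplus M'$. In particular $\K$ is unramified outside $3$, and hence $\K=\Q(\eps)$.

Now take $\varpi=\sqrt{-3}$. Here $r=r'=-k$, with $\sum n_j=4+2k$. Since the $n_j$ are positive, we have $k\ge0$ and $n_j\ge\max(1,k)$. Write
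\[\ell=\ell_0+\sum d_j\wedge y_j,\qquad \ell_0\in{\textstyle\bigwedge^2}M,\quad d_j\in M.\]
We also have $\rho\in\bigwedge^4W$ and $\bar\rho=u\varpi^{-k}x_1'x_2'x_3'x_4'$ with $u$ a unit. By \eqref{rho}, $\ell^2/2\equiv-(\rho+\bar\rho)$ modulo $\varpi$. The terms of degrees $2$ and $1$ in the $y_j$ give
\begin{equation}\label{congr}
d_i\wedge d_j\equiv0,\qquad
\ell_0\wedge d_j\equiv\pm u\varpi^{n_j-k}\,x_1\cdots\widehat{x_j}\cdots x_4\pmod\varpi .
\end{equation}
By the first congruence, the $d_j$ span at most a line modulo $\varpi$. By the second, at most one $n_j$ equals $k$. So $4+2k\ge4k+3$, which gives $k=0$ and $n_j=1$ for all $j$.

It follows that $\ell_0^2/2\equiv-2\rho\not\equiv0$ modulo $\varpi$. So $\ell_0$ is nondegenerate on $M$ modulo $\varpi$, and \eqref{congr} shows that every $d_j$ is divisible by $\varpi$.

Consider the rational endomorphism which is $\eps$ on $W$ and $\bar\eps$ on $\bar W$. It preserves $\Lambda_R=M\oplus M'$ at the primes not dividing $3$. At $\sqrt{-3}$ it sends $x_j$ to $\eps x_j$ and $y_j$ to $\bar\eps y_j-x_j$. Thus it preserves $\Lambda$, and its transpose defines the module structure in (1). At every prime, $M$ and $M'$ are the modules of linear and antilinear maps $H\to R$. The form $\rho$ has order $0$ everywhere, which gives (2).

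For (3), let $h$ be the part of $\ell$ which is linear in the first variable and antilinear in the second. Its local matrix $c$ is the matrix of $\ell\in W\wedge\bar W$ in bases of $M$ and $M'$. This matrix is integral away from $3$ because $\Lambda_R=M\oplus M'$. It is integral at $\sqrt{-3}$ because $d_j=\varpi\sum_ic_{ij}x_i$ is divisible by $\varpi$. At every prime, \eqref{rho} gives
\[\ord(\det c)+\sum n_j=\ord(9),\]
so $\det c$ is a unit by \eqref{orders}. The signature is read off from $\ell=\sqrt3\,\mu$.
\end{proof}

\begin{prop}\label{lattice}
There is a unimodular symplectic lattice $(L,\vt)$ of rank $4$ such that $H=L\otimes\Z[\eps]$ and the following holds. Write the elements of $H$ as $a\eps-b\eps^2$ with $a,b\in L$. Let $\vt_1,\vt_2,\vt_3$ be the pull-backs of $\vt$ by the maps $a$, $b$ and $a+b$. Then
\[\ell=\vt_1+\vt_2+\vt_3,\qquad \Phi=\vt_1\vt_2+\frac{\vt_3^2}{2}.\]
\end{prop}

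\begin{proof}
The function $h(x,x)/\sqrt{-3}$ is an indefinite integral quadratic form in eight variables. By Meyer's theorem there is an isotropic vector $e$, which we take primitive over $\Z[\eps]$. Choose $f$ with $h(e,f)=1$. Replacing $f$ by $f+\lambda e$ adds $\lambda-\bar\lambda$ to $h(f,f)\in\sqrt{-3}\,\Z$, so we may assume that $h(f,f)=0$.

On the orthogonal complement of $e$ and $f$, the form $h$ is unimodular and $ih$ has signature $(1,1)$. There the Hermitian form $h/\sqrt{-3}$ has determinant $-1/3$. Since $1/3$ is a norm from $\Q(\eps)$, this form is isotropic, and we can repeat the argument. Hence $H=L\otimes\Z[\eps]$ and $h(as,bt)=\vt(a,b)s\bar t$.

Let $\psi$ be the $\Z[\eps]$-bilinear extension of $\vt$. Then $\rho=u\psi^2/2$ for a unit $u$. Evaluating \eqref{rho} on a symplectic basis of $L$, we find that $3$ divides $4+u+\bar u$. So $u$ is a cube root of unity. After replacing $L$ by $\eps^jL$ for a suitable $j$, we may assume that $u=1$.

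In the coordinates $a,b$ we have
\[\ell=\vt_1+\vt_2+\vt_3,\qquad \psi=-(\eps\vt_1+\eps^2\vt_2+\vt_3).\]
Therefore $3\Phi=\frac12(\ell^2+\psi^2+\bar\psi^2)=3\vt_1\vt_2+\frac32\vt_3^2$.
\end{proof}

\section{Proof of the main theorem}

Let $\sD$ be the space of Hodge structures of weight one on $H$ which are compatible with $\Z[\eps]$ and polarized by $\ell$, with $i\ell(z,\bar z)>0$ on $H^{1,0}$. This is the symmetric domain of $SU(2,2)$, so it is connected of dimension $4$. The group $SU(2,2)$ fixes $\ell$ and $\rho$, and hence $\Phi$ is a Hodge class at every point of $\sD$.

Let $\sA\to\sD$ be the corresponding family of polarized abelian fourfolds. It has $A$ as a fibre. By Proposition~\ref{lattice}, neither the family nor the classes $\ell$ and $\Phi$ depend on $S$.

Let $C$ be a curve of genus $2$ whose Jacobian $B$ has endomorphism ring $\Z$. Identify $(L,\vt)$ with $H^1(C,\Z)$ and its intersection form. Then $H=L\oplus L=H^1(B\times B,\Z)$ defines a point $o\in\sD$, with $\sA_o=B\times B$. The forms $\vt_1,\vt_2,\vt_3$ are the classes of $C\times0$, of $0\times C$ and of the diagonal copy of $C$. Hence
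\[\Phi=[C\times C]+[\Delta].\]

In the next lemma we regard Chern characters as homology classes. With this convention the subscheme $S\subset A$ has $\ch(\Oh_S)=\Phi-\ell+2[\mathrm{pt}]$.

\begin{lem}\label{limit}
Every closed subscheme $Z\subset B\times B$ with $\ch(\Oh_Z)=\Phi-\ell+2[\mathrm{pt}]$ is a translate of $Z_C$.
\end{lem}

\begin{lem}\label{tangent}
The tangent space to the Hilbert scheme of $B\times B$ at $Z_C$ is spanned by the infinitesimal translations.
\end{lem}

We first deduce the theorem from these two lemmas.

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is contained in Propositions~\ref{normalform} and~\ref{embedding}.

By Proposition~\ref{embedding} and (E), the point $[S]$ lies on an irreducible component $\sH$ of the relative Hilbert space of $\sA/\sD$ whose image in $\sD$ contains an open set. This component is proper over $\sD$, so it maps onto $\sD$. It is invariant under translations, and so $\dim\sH\ge8$.

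The Chern character is constant in a flat family. By Lemma~\ref{limit}, the fibre of $\sH$ over $o$ therefore consists of the translates of $Z_C$. By Lemma~\ref{tangent}, the whole relative Hilbert space has tangent dimension at most $8$ at these points. It is thus smooth there, and $\sH$ is its only component through $[Z_C]$. Moreover $\sH\to\sD$ is a submersion along the fibre over $o$.

In particular $\sH$ does not depend on $S$. Its smooth members form a dense Zariski open subset, which contains every surface of Set-Up~\ref{setup}, including those constructed by Schoen. Conversely, all smooth members satisfy Set-Up~\ref{setup}, because the existence of a pencil of genus $\ge2$ is a topological property \cite{Ca}. For the same reason these surfaces form an open and closed subset of the moduli space. This subset is irreducible. Since $h^0(N)=4$, its dimension is $\dim\sD=4$. This proves (2).

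The fibres of $\sH\to\sD$ near $o$ are smooth and connected. The finite part of the Stein factorization therefore has degree one, and so it is an isomorphism onto the manifold $\sD$. Hence all fibres of $\sH$ are connected. The translates of $S$ form a closed subset of their fibre, which is also open because $h^0(N)=4$. So they fill the fibre.

Let $S'\subset A$ be as in (3). It has the same $\Phi$ as $S$, and hence the same $\ell$ by Proposition~\ref{numbers}. The argument above puts $S'$ in the same fibre of $\sH$ as $S$. This proves (3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{limit}]
Let $p_1,p_2\colon B\times B\to B$ be the projections. The cycle of $Z$ has degree $1$ over each factor. So exactly one component $Z_1$ dominates the first factor, and it does so birationally and with multiplicity one. Thus $Z_1$ is a translate of the graph of multiplication by an integer $n$.

Let $\beta\ne0$ be a holomorphic $2$-form on $B$, and put $\sigma_o=p_1^*\beta-p_2^*\beta$. This form vanishes on $C\times C$ and on $\Delta$, so $\sigma_o\wedge\bar\sigma_o$ has integral zero on $\Phi$. Hence $\sigma_o$ vanishes on every two-dimensional component of $Z$, and $n^2=1$. The map $p_1-p_2$ has degree $2$ on $\Phi$ and degree $16$ on the graph of $-1$. Therefore $n=1$.

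The rest of the cycle has class $[C\times C]$. Its components dominate neither factor, so they are products of curves. The N\'eron--Severi group of $B$ is generated by $C$. Hence there is just one such component, it has multiplicity one, and it is a product of two translates of $C$.

After a translation, $Z$ thus contains the reduced scheme
\[Z'=(C\times(C+b))\cup\Delta\]
for some $b\in B$. The kernel $\mathcal I$ of $\Oh_Z\to\Oh_{Z'}$ has support of dimension $\le1$. The two components of $Z'$ meet in the scheme $C\cap(C+b)$, and
\[\ch(\Oh_{C\times C})=\vt_1\vt_2-\vt_1-\vt_2+[\mathrm{pt}],\qquad
\ch(\Oh_\Delta)=\frac{\vt_3^2}{2}.\]

If $b\ne0$, the intersection is finite. The $1$-cycle of $\mathcal I$ then has class $-\vt_3$, which is not effective. So $b=0$ and $Z'=Z_C$. The diagonal copy of $C$ has $\ch(\Oh_C)=\vt_3-[\mathrm{pt}]$. Therefore $\ch(\mathcal I)=0$, and $\mathcal I=0$.
\end{proof}

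\begin{proof}[Proof of Lemma \ref{tangent}]
Near a point of the double curve $C$ there are coordinates in which
\[\Delta=\{x_1=x_4=0\},\qquad C\times C=\{x_2=x_4=0\}.\]
A section $\varphi$ of the normal sheaf of $Z_C$ is given there by the two functions $\varphi(x_1x_2)$ and $\varphi(x_4)$. It induces a normal vector field on each component, with at most a simple pole along $C$. On $\Delta$ the entries of this field are $\varphi(x_1x_2)/x_2$ and $\varphi(x_4)$.

The normal bundle of $\Delta$ is trivial and $h^0(B,\Oh(C))=1$. Hence the field on $\Delta$ is constant. In particular $\varphi(x_1x_2)$ vanishes on $C$, and so the field on $C\times C$ is also regular.

The normal bundle of $C\times C$ is $p_1^*K_C\oplus p_2^*K_C$, and all its sections come from translations. After subtracting a translation, we may assume that $\varphi$ vanishes on $C\times C$. Then $\varphi(x_4)$ vanishes along $C$. This means that the constant field on $\Delta$, viewed as a vector field on $B$, is tangent to $C$ at every point of $C$. As $C$ has genus $2$, this field is zero. Hence $\varphi=0$.
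\end{proof}

\section{Examples, remarks and open problems}

The inversion of $A$ preserves every homology class of even degree. Part (3) of Theorem~\ref{main} therefore has the following consequence; compare the description of the canonical map in \cite{CMR}.

\begin{cor}
Every surface as in Theorem~\ref{main} is, after a translation, symmetric in its Albanese variety. Its canonical system is free from base points, and the canonical map factors through the quotient by the inversion.
\end{cor}

\begin{proof}
By (3), $-S$ is a translate of $S$. The inversion acts trivially on $H^0(K_S)$ by Lemma~\ref{sigma}, and there are no base points by Proposition~\ref{unram}.
\end{proof}

\begin{ex}
The assumption on pencils cannot be dropped. Let $C_1\to C$ be an \'etale double cover of a curve of genus $2$, and let $C_2\to C'$ be another such cover. The quotient of $C_1\times C_2$ by the diagonal involution is a minimal surface with $q=4$, $p_g=5$ and $K^2=16$. It maps onto $C$, so it is not homeomorphic to a Schoen surface.
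\end{ex}

The proof of Theorem~\ref{main} identifies the marked Schoen surfaces with the points of an open subset of $\sD$. It says very little about the other points.

\begin{problem}
Describe the complement of this open subset and the singular surfaces lying over it. In particular, does it contain anything besides the images of the loci of the products $B\times B$ under the arithmetic group?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BNP} M.A.~Barja, J.C.~Naranjo, G.P.~Pirola: {\em On the topological index of irregular surfaces.} J. Algebraic Geom. {\bf 16} (2007) 435--458.

\bibitem{Be} A.~Beauville: {\em L'in\'egalit\'e $p_g\ge2q-4$ pour les surfaces de type g\'en\'eral.} Appendix to a paper of O.~Debarre, Bull. Soc. Math. France {\bf 110} (1982) 343--346.

\bibitem{Bl} S.~Bloch: {\em Semi-regularity and de Rham cohomology.} Invent. Math. {\bf 17} (1972) 51--66.

\bibitem{Ca} F.~Catanese: {\em Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations.} Invent. Math. {\bf 104} (1991) 263--289.

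\bibitem{CP} A.~Causin, G.P.~Pirola: {\em Hermitian matrices and cohomology of K\"ahler varieties.} Manuscripta Math. {\bf 121} (2006) 157--168.

\bibitem{CMR} C.~Ciliberto, M.~Mendes Lopes, X.~Roulleau: {\em On Schoen surfaces.} Comment. Math. Helv. {\bf 90} (2015) 59--74.

\bibitem{Fu} W.~Fulton: {\em Intersection theory.} Springer-Verlag (1984).

\bibitem{GL} M.~Green, R.~Lazarsfeld: {\em Higher obstructions to deforming cohomology groups of line bundles.} J. Amer. Math. Soc. {\bf 4} (1991) 87--103.

\bibitem{HP} C.~Hacon, R.~Pardini: {\em Surfaces with $p_g=q=3$.} Trans. Amer. Math. Soc. {\bf 354} (2002) 2631--2638.

\bibitem{LP} R.~Lazarsfeld, M.~Popa: {\em Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds.} Invent. Math. {\bf 182} (2010) 605--633.

\bibitem{MP} M.~Mendes Lopes, R.~Pardini: {\em On surfaces with $p_g=2q-3$.} Adv. Geom. {\bf 10} (2010) 549--555.

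\bibitem{MPP} M.~Mendes Lopes, R.~Pardini, G.P.~Pirola: {\em On surfaces of general type with $q=5$.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 11} (2012) 999--1007.

\bibitem{PP} G.~Pareschi, M.~Popa: {\em Strong generic vanishing and a higher-dimensional Castelnuovo--de Franchis inequality.} Duke Math. J. {\bf 150} (2009) 269--285.

\bibitem{Pi} G.P.~Pirola: {\em Surfaces with $p_g=q=3$.} Manuscripta Math. {\bf 108} (2002) 163--170.

\bibitem{RRS} C.~Rito, X.~Roulleau, A.~Sarti: {\em Explicit Schoen surfaces.} Algebr. Geom. {\bf 6} (2019) 410--426.

\bibitem{Sc} C.~Schoen: {\em A family of surfaces constructed from genus 2 curves.} Internat. J. Math. {\bf 18} (2007) 585--612.

\bibitem{Si} C.~Simpson: {\em Subspaces of moduli spaces of rank one local systems.} Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 26} (1993) 361--401.

\bibitem{Xi} G.~Xiao: {\em L'irr\'egularit\'e des surfaces de type g\'en\'eral dont le syst\`eme canonique est compos\'e d'un pinceau.} Compositio Math. {\bf 56} (1985) 251--257.

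\end{thebibliography}
\end{document}
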